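# Mixed Weyl laws for GL(2) with a logarithmic saving, uniformly in the number field

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a mixed Weyl law for every similarity class of cuspidal automorphic representations of GL(2) over a number field, with arbitrary ramification at all places. The remainder is smaller than the usual boundary term by the logarithm of the main term. The saving is therefore simultaneous in the spectral parameters, the weights, the level and the discriminant. The constants are absolute: they do not depend on the field or on its degree. We also obtain the secondary terms, a multiplicity bound, and the equidistribution of Hecke eigenvalues within a similarity class. The proof combines an explicit invariant trace formula with Breuillard's height gap theorem.

## Introduction

The number of Maass cusp forms for $\mathrm{SL}_2(\mathbb Z)$ with eigenvalue at most $\frac14+T^2$ is
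$$\frac{T^2}{12}-\frac2\pi T\log T+\frac{2+\log(\pi/2)}{\pi}\,T+O\Big(\frac T{\log T}\Big);$$
see [He]. Palm [Pa] divided the cuspidal spectrum of GL(2) over a number field into similarity classes. He proved a Weyl law that is uniform in the class, but has no logarithmic saving. We show that the saving holds in every aspect at once, including that of the field.

### Similarity classes and spectral parameters

Let $F$ be a number field of degree $n$ and absolute discriminant $D$, and let $\omega$ be a unitary Hecke character. Write $\mathcal J(\mu_1,\mu_2,s)$ for the normalized induction of $\mu_1(a)\mu_2(b)|a/b|_v^s$. A *local class* $\mathfrak X_v$ is one of the following.

- A single square-integrable representation with central character $\omega_v$. We write $\sigma_v$ for its Jacquet–Langlands transfer, and $k_v$ for its weight if $v$ is real.
- The set of irreducible unitarizable $\mathcal J(\mu_{1,v},\mu_{2,v},i\xi)$, for fixed unitary characters with product $\omega_v$. We normalize $\chi_v=\mu_{1,v}/\mu_{2,v}$ to be trivial on $\mathbb R_{>0}$, or on a fixed uniformizer.

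In the second case put $w_v=2$ if $\chi_v=1$, and $w_v=1$ otherwise. If $w_v=1$, the parameter $\xi$ is real. If $w_v=2$, it is defined up to sign. It may then also lie in $i(-\frac12,\frac12)$ or, for finite $v$, in $\pi/\log q_v+i(-\frac12,\frac12)$. For complex $v$ write $\chi_v(e^{i\vartheta})=e^{im_v\vartheta}$, and for real $v$ put $m_v=0$.

Choose local classes, almost all unramified. The *similarity class* $\mathfrak X$ is the set of cuspidal $\pi$ with $\pi_v\in\mathfrak X_v$ for all $v$. Let $S_\infty^{ps}$ be the set of archimedean places of principal series type, and put $r=|S_\infty^{ps}|$. The Plancherel measures at these places are
$$d\nu_v=\frac{\xi\tanh\pi\xi}{8\pi^2}d\xi,\qquad \frac{\xi\coth\pi\xi}{4\pi^2}d\xi,\qquad \frac{\xi^2+m_v^2/16}{4\pi^4w_v}d\xi$$
for $v$ real with $w_v=2$, real with $w_v=1$, and complex, respectively. At a finite principal series place, $\nu_v$ is a probability measure on $\mathbb R/\frac{2\pi}{\log q_v}\mathbb Z$. It is uniform if $w_v=1$, and proportional to $|1-q_v^{2i\xi}|^2|1-q_v^{2i\xi-1}|^{-2}d\xi$ if $w_v=2$. Put
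$$C_{\mathfrak X}=2D^{3/2}\zeta_F(2)\prod_vC_v,\qquad 
C_v=\begin{cases}(k_v-1)/4\pi^2,& v\text{ real, square-integrable},\\ \frac12(q_v-1)\dim\sigma_v,& v\text{ finite, square-integrable},\\ q_v^{N}+q_v^{N-1},& v\text{ finite},\ \mathrm{cond}(\chi_v)=\mathfrak p_v^N,\ N\ge1,\\ 1,&\text{otherwise.}\end{cases}$$

### The main result: a uniform, mixed Weyl law

Given $T_v\ge1$ for $v\in S_\infty^{ps}$, define
$$N=\#\{\pi\in\mathfrak X:|\xi_v(\pi)|\le T_v\text{ for all }v\in S_\infty^{ps}\},$$
$$V=C_{\mathfrak X}\prod_{v\in S_\infty^{ps}}\nu_v([-T_v,T_v]),\qquad \tau=\sum_{v\in S_\infty^{ps}}\frac1{T_v}.$$
If $S_\infty^{ps}$ consists of one real place, put $V'=a_{\mathfrak X}T\log T+b_{\mathfrak X}T$, with the constants (3.1). Here $a_{\mathfrak X}=0$ unless $F=\mathbb Q$ and no local class is square-integrable. In all other cases put $V'=0$.

**Theorem A.** *There is an absolute constant $A$ such that, for every number field, every similarity class with $r\ge1$, and all $T_v\ge 1$,*
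$$|N-V-V'|\le V\Big(\exp\Big(\frac{A\,r\,\tau}{\log(2+V)}\Big)-1\Big).$$
*In particular, with an implied constant depending on $r$ alone,*
$$N=V+V'+O_r\Big(\frac{V}{\log(2+V)}\sum_v\frac1{T_v}\Big).$$

This rests on a power saving for smooth counts. Let $P\supset S_\infty^{ps}$ be a finite set of principal series places. For $v\in P$ choose a function $h_v$, even if $w_v=2$, as follows.

- For $v\mid\infty$, let $h_v(\xi)=\int g_v(x)e^{i\xi x}dx$, with $g_v$ smooth and supported in $[-L_v,L_v]$, where $L_v\ge1$. Choose $T_v\ge1$ and put $H_v=\int|h_v(\xi)|(1+|\xi|/T_v)\,d\xi$.
- For finite $v$, let $h_v(\xi)=\sum_{|j|\log q_v\le L_v}c_jq_v^{ij\xi}$, where $L_v\ge\log q_v$. Put $H_v=\sum|c_j|$.

Set $\Lambda=\sum L_v$, $H=\prod H_v$, $Y=2+\sum_{v\in S_\infty^{ps}}(T_v+|m_v|)$, and
$$\mathcal E(h)=\sum_{\pi\in\mathfrak X}\prod_{v\in P}h_v(\xi_v(\pi))-C_{\mathfrak X}\prod_{v\in P}\int h_v\,d\nu_v .$$

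**Theorem B.** *There are absolute constants $C,\delta>0$ such that*
$$|\mathcal E(h)|\le Ce^{C\Lambda}C_{\mathfrak X}^{1-\delta}H\log Y.$$

### Applications

Call a set $I_v$ *admissible* if it is an interval (when $w_v=1$), or the union of an interval and its negative (when $w_v=2$).

**Corollary C.**

1. *If $r=0$, then $\#\mathfrak X=C_{\mathfrak X}+O(C_{\mathfrak X}^{1-\delta})$, with absolute constants.*
2. *Let $x_v\in\mathbb R$ for $v\in S_\infty^{ps}$, and put $M=C_{\mathfrak X}\prod_{v\text{ real}}(1+|x_v|)\prod_{v\text{ complex}}(1+x_v^2+m_v^2)$. Then*
$$\#\Big\{\pi\in\mathfrak X:|\mathrm{Re}\,\xi_v(\pi)-x_v|\le\frac1{\log(2+M)}\text{ for all }v\in S_\infty^{ps}\Big\}\ll_r\frac M{\log^r(2+M)}.$$
3. *Let $u$ be a finite principal series place and $I_u$ admissible. Among the representations counted by $N$, the number with $\mathrm{Re}\,\xi_u(\pi)\in I_u$ is*
$$V\Big(\nu_u(I_u)+O_r\Big(\frac{\log q_u}{\log(2+V)}\Big)\Big).$$
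4. *Let $U\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ be an open subgroup with $\det U=\widehat{\mathbb Z}^\times$, and let $\Gamma=U\cap\mathrm{SL}_2(\mathbb Z)$. For $T\ge2$, the number of Maass cusp forms for $\Gamma$ with eigenvalue at most $\frac14+T^2$ is*
$$\frac{\mathrm{vol}(\Gamma\backslash\mathbb H)}{4\pi}T^2+a_\Gamma T\log T+b_\Gamma T+O\Big(\mathrm{vol}(\Gamma\backslash\mathbb H)\frac{T}{\log T}\Big),$$
*for certain constants $a_\Gamma,b_\Gamma$ and an absolute implied constant.*

### Comparison with earlier work

The remainder in [Pa] is $O_F(V\tau)$, with a further logarithmic term in general, and the complex places there are unramified. That work suggests that a uniform remainder as in (4) might be possible over $\mathbb Q$, and it raises the question answered by (3). We use none of its results, and our constants do not all agree with those printed there. In particular, the coefficient of $T\log T$ depends on the class.

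For a fixed space, a logarithmic saving is classical [Be, Ra, He]. Over a fixed field, Brumley and Milićević [BM] obtain a logarithmic saving in the level for families of given conductor. Weinstein [We] counts Hilbert modular forms of given inertial type. Bruggeman and Miatello [BrM] treat mixed families weighted by Fourier coefficients. For holomorphic forms over $\mathbb Q$, the rate in (3) is that of Murty and Sinha [MS]. For varying fields, limit multiplicity and density theorems are proved in [Fr, Ma, FHMM].

Invariant forms of the GL(2) trace formula and transforms of its weighted orbital integrals have been studied extensively; see [La, AHS, JZ, Ch]. We derive the form we need. The use of the height gap to control the thin part of an arithmetic quotient is due to Frączyk, Hurtado and Raimbault [FHR]. Section 2.2 adapts their idea.

### Outline and remaining questions

Part I contains the global argument and takes the local results for granted. They are proved in Part II.

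We do not claim that the remainder in Theorem A is optimal. For $\mathrm{SL}_2(\mathbb Z)$ itself it is the classical $O(T/\log T)$, which we have not been able to improve.

Throughout, $C$, $c$ and implied constants are positive and absolute unless indicated, and may change from line to line.

# Part I — The trace formula and the count

## 1. The explicit trace formula

### 1.1 Notation

Absolute values are normalized. The measure $dx$ on $F_v$ gives $\mathfrak o_v$ volume one, or is Lebesgue measure on $\mathbb R$, or twice Lebesgue measure on $\mathbb C$. Correspondingly, $\zeta_v(s)$ is $(1-q_v^{-s})^{-1}$, $\pi^{-s/2}\Gamma(s/2)$ or $(2\pi)^{1-s}\Gamma(s)$. Put $d^\times a=\zeta_v(1)\,da/|a|$.

Global $L$-functions have no archimedean factors. We write $\zeta_F(s)=\lambda_{-1}/(s-1)+\lambda_0+\cdots$. Put $\ell_v=\log q_v/(q_v-1)$ for finite $v$ and $\ell_v=0$ otherwise.

Let $K_v$ be the standard maximal compact subgroup, with probability measure. Let $\|\cdot\|$ be the $K_v$-invariant function on $F_v^2$ with $\|(a,0)\|=|a|$. The group $\mathrm{PGL}_2(F_v)$ carries the quotient of $|\det g|^{-2}\prod dg_{ij}$ by $dz/|z|$. In Iwasawa coordinates this is $\zeta_v(2)^{-1}d^\times a\,dx\,dk$. The quotient $\mathrm{PGL}_2(F)\backslash \mathrm{PGL}_2(\mathbb A)$ has volume $2D^{3/2}$.

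Let $f_v$ be smooth, $K_v$-finite and compactly supported modulo the center, with $f_v(zg)=\bar\omega_v(z)f_v(g)$. Define
$$\theta_v(t,d)=|d|^{-1/2}\iint f_v\begin{pmatrix}x&y\\-(x^2-tx+d)/y&t-x\end{pmatrix}\frac{dx\,dy}{|y|}.\tag{1.1}$$
Thus $\theta_v\,|d|^{-3/2}dt\,dd$ is the image of $f_v\,dg$ under trace and determinant.

By Weyl's integration formula, $\theta_v(t,d)$ is $|t^2/d-4|^{1/2}$ times the orbital integral of a regular element $\gamma$ with these invariants. Here the centralizer carries the measure $|4e|^{1/2}dx\,dy/|x^2-ey^2|$, where $F_v[\gamma]=\{x+y\sqrt e\}$. The function $\theta_v$ is Hölder continuous (§4.1), so we may define
$$\theta_v^\flat(t,d)=\frac{\partial}{\partial z}\Big|_{z=0}\ \frac{\zeta_v(1-z)}{\zeta_v(z)}\int_{F_v}\theta_v(t+y,d)\,|y|^{z-1}dy.\tag{1.2}$$
Put
$$\mathcal A_v(a)=\frac{\theta_v(1+a,a)}{\zeta_v(1)},\qquad \mathcal A^\flat_v(a)=\frac{\theta^\flat_v(1+a,a)}{\zeta_v(1)}.$$
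The first of these is the Abel transform:
$$\mathcal A_v(a)=\int\Phi_v(a,x)\,dx,\qquad \Phi_v(a,x)=\frac{|a|^{-1/2}}{\zeta_v(2)}\int_{K_v}f_v\Big(k^{-1}\begin{pmatrix}a&x\\0&1\end{pmatrix}k\Big)dk .$$
With $\mathcal J_\mu=\mathcal J(\mu,\omega_v/\mu,0)$, it satisfies
$$\mathrm{tr}\,\mathcal J_\mu(f_v)=\int\mathcal A_v(a)\mu(a)\,d^\times a.\tag{1.3}$$

For finite $v$, call $f_v$ *basic* if it equals $\zeta_v(2)\,\bar\mu\circ\det$ on $F_v^\times K_v$ and vanishes elsewhere, where $\mu^2=\omega_v$. Then $\mathcal A_v=\bar\mu\,\mathbf 1_{\mathfrak o^\times}$, and by §4.2
$$\mathcal A_v^\flat(a)=\bar\mu(a)\log q_v\cdot\begin{cases}-\sum_{1\le j\le v(a-1)}q_v^{-j},&v(a)=0,\\ q_v^{-|j|},&v(a)=2j\ne0,\\0,&v(a)\text{ odd}.\end{cases}\tag{1.4}$$

### 1.2 The formula

**Proposition 1.1.** *Let $f=\bigotimes f_v$, with almost all $f_v$ basic and unramified. Write $\mathcal A=\prod_v\mathcal A_v$ and $\mathcal A^{u}=\prod_{v\ne u}\mathcal A_v$. Then*
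$$\sum_{\pi\text{ cuspidal}}\mathrm{tr}\,\pi(f)=2D^{3/2}f(1)+J_{\rm ell}+J_{\rm spl}-J_{\rm one},$$
*where*
$$J_{\rm ell}=2D^{1/2}\sum_{[t,d]}\iota(t)\,L(1,\eta)\prod_{v\mid\infty}\theta_v(t,d)\prod_{v\nmid\infty}\frac{\theta_v(t,d)}{L_v(1,\eta)},$$
$$J_{\rm spl}=D^{1/2}\lambda_0\mathcal A(1)+D^{1/2}\lambda_{-1}\sum_{\alpha\in F^\times}\Big(\sum_u\big(\mathcal A_u^\flat(\alpha)+\mathbf 1_{\alpha=1}\ell_u\mathcal A_u(1)\big)\mathcal A^u(\alpha)-\mathcal A(\alpha)\log D\Big),$$
$$J_{\rm one}=\sum_{\mu^2=\omega}\Big(\mathrm{tr}(\mu\circ\det)(f)+\tfrac14\mathrm{tr}\,\mathcal J_\mu(f)\Big).$$
*Here $[t,d]$ runs over the pairs in $F\times F^\times$ with $t^2-4d$ a non-square, modulo $(t,d)\sim(bt,b^2d)$. The character $\eta$ is that of $F(\sqrt{t^2-4d})$. We have $\iota(0)=\frac12$ and $\iota(t)=1$ otherwise.*

*Proof.* We start from the trace formula of [GJ, Theorem 6.33]. The identity, elliptic and one-dimensional terms there are the ones stated. For the elliptic term, use that an anisotropic torus in $\mathrm{PGL}_2$ has Tamagawa number $2$, and has index two in the centralizer exactly when $t=0$.

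Put $\mathcal W_v(a)=\int\Phi_v(a,x)\log\|(a-1,x)\|\,dx$. We have $\mathrm{vol}(F^\times\backslash\mathbb A^1)=D^{1/2}\lambda_{-1}$. After the product formula is applied to $\alpha-1$, the hyperbolic term is
$$D^{1/2}\lambda_{-1}\sum_{\alpha\ne1}\sum_u\mathcal W_u(\alpha)\mathcal A^u(\alpha).$$
The parabolic term is $D^{1/2}$ times the finite part at $s=1$ of $\prod_v\int\Phi_v(1,x)|x|^sd^\times x$. Factoring out $\zeta_F(s)$ turns it into
$$D^{1/2}\Big(\lambda_0\mathcal A(1)+\lambda_{-1}\sum_u\big(\mathcal W_u(1)+\ell_u\mathcal A_u(1)\big)\mathcal A^u(1)\Big).$$
The remaining terms are
$$-\frac14\sum_{\mu^2=\omega}\mathrm{tr}\big(\mathcal M(0)\mathcal J_\mu(f)\big)+\frac12\int\mathrm{tr}\big(\mathcal M(0)^{-1}\mathcal M'(0)\mathcal J_\mu(f)\big)\,d\mu .$$
Here $\mathcal M(s)$ is the intertwiner on $\mathcal J(\mu,\omega/\mu,s)$. The measure $d\mu$ on unitary Hecke characters is $d\xi/2\pi$ on each line $\mu|\cdot|^{i\xi}$.

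On Godement sections, $\mathcal M(s)$ is the symplectic Fourier transform of $\mathbb A^2$ [Ja, §19]. Let $\mathcal F_v(s)$ be the local transforms of §4.2, let $\chi=\mu^2/\omega$, and let $S$ be a large finite set of places. Up to a factor independent of $s$, which is $1$ if $\chi=1$,
$$\mathcal M(s)=D^{-2s}\frac{L^S(1-2s,\bar\chi)}{L^S(1+2s,\chi)}\bigotimes_{v\in S}\mathcal F_v(s).$$
Hence $\mathcal M(0)=-1$ if $\chi=1$, and
$$\tfrac12\mathcal M(0)^{-1}\mathcal M'(0)=-\log D-2\,\mathrm{Re}\frac{(L^S)'}{L^S}(1,\chi)+\sum_{u\in S}\tfrac12\mathcal F_u(0)^{-1}\mathcal F_u'(0).$$

Poisson summation reads $\int\widehat\Psi(\mu)\,d\mu=D^{1/2}\lambda_{-1}\sum_{\alpha}\Psi(\alpha)$. By (1.3), the first summand gives the term with $\log D$. By Proposition 4.2, the summand at $u\in S$ gives
$$D^{1/2}\lambda_{-1}\sum_\alpha\mathcal B_u(\alpha)\mathcal A^u(\alpha),\qquad \mathcal B_u=\mathcal A_u^\flat-\mathcal W_u.\tag{1.5}$$

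In the middle summand, replace $1$ by $1+\epsilon$, expand the Dirichlet series, and apply Poisson summation term by term. This gives the sum of (1.5) over $u\notin S$, with an extra factor $q_u^{-\epsilon|u(\alpha)|/2}$. By the product formula and the compact support of the $\mathcal A_v$, only finitely many terms survive.

Now let $\epsilon\to0$. Away from the pole we may use dominated convergence. Indeed, the trace decays rapidly, while the logarithmic derivative grows at most polynomially by the classical zero-free region [IK, Ch. 5]. At each $\mu$ with $\mu^2=\omega$, the pole contributes the kernel $2\epsilon/(\epsilon^2+4\xi^2)$, which has mass $\frac12$ for $d\xi/2\pi$. We must therefore subtract $\frac12\mathrm{tr}\,\mathcal J_\mu(f)$ from the limit. Together with the term $+\frac14\mathrm{tr}\,\mathcal J_\mu(f)$, this gives the formula. ∎

### 1.3 The test functions

Fix $\mathfrak X$ and data as in Theorem B. For $v\notin P$ put $h_v=H_v=1$ and $L_v=0$. Let $R$ consist of the archimedean places, the places of $P$, and the finite places where $\mathfrak X_v$ is square-integrable or $w_v=1$.

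At a square-integrable place, let $f_v$ be a pseudo coefficient [CD, Ka]. Let $B_v$ be the quaternion division algebra over $F_v$, with the measure corresponding to ours. The orbital integrals of a pseudo coefficient and the character identity of [JL] give
$$f_v(1)=\frac{\dim\sigma_v}{\mathrm{vol}(B_v^\times/F_v^\times)},\qquad \theta_v(t,d)=-\frac{|t^2/d-4|^{1/2}\ \overline{\mathrm{tr}\,\sigma_v(\gamma)}}{\mathrm{vol}(F_v[\gamma]^\times/F_v^\times)}\tag{1.6}$$
when $X^2-tX+d$ is irreducible with root $\gamma\in B_v$. Otherwise $\theta_v(t,d)=0$. In particular $\mathcal A_v=0$.

For $v\mid\infty$ put $M_v=H_v$. Put $Y_v=k_v$ if $\mathfrak X_v$ is square-integrable, and $Y_v=Y$ otherwise. For finite $v$ put $M_v=|2|_v^{-1}C_v^{1/2}H_v$ and $Y_v=2q_vC_v/|2|_v$.

**Proposition 1.2.** *The remaining $f_v$ can be chosen so that the following hold at all places.*

(a) *On an infinite-dimensional irreducible unitary representation with central character $\omega_v$, the trace of $f_v$ is $h_v$ if the representation lies in $\mathfrak X_v$, and $0$ otherwise. Moreover $2D^{3/2}f(1)=C_{\mathfrak X}\prod_{v\in P}\int h_v\,d\nu_v$.*

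(b) *$\theta_v(t,d)=0$ unless $|t^2/d|_v\le e^{L_v}\max(1,|4|_v)$. Also $\mathcal A_v(a)=0$ unless $|\log|a|_v|\le L_v$.*

(c) *$|\theta_v|\ll M_v$ and $|\mathcal A_v^\flat(a)|\ll M_v(\log Y_v+L_v+|\log|a|_v|)$.*

(d) *For $v\notin R$ the function $f_v$ is basic. If $\theta_v(t,d)\ne0$, we can then scale so that $d\in\mathfrak o_v^\times$ and $t\in\mathfrak o_v$. If also $t^2-4d$ is a unit, then $|\theta_v(t,d)|=L_v(1,\eta)$.*

This is proved in §§5–6. By (a) and multiplicity one,
$$\mathcal E(h)=J_{\rm ell}+J_{\rm spl}-J_{\rm one}.$$

## 2. Estimates for the distributions

### 2.1 A first bound

Put $Q=\prod_{v\nmid\infty}C_v$, and let $\mathbf k$ be the product of the weights $k_v$.

**Proposition 2.1.** *For every $\epsilon>0$,*
$$|\mathcal E(h)|\le C(\epsilon)^n\,|\mathrm{Cl}_F[2]|\,(DQ)^{1/2+\epsilon}e^{4\Lambda}H\log(\mathbf kY).$$
*In particular $|\mathcal E(h)|\le C^nC_{\mathfrak X}^{3/4}e^{4\Lambda}H\log Y$.*

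*Proof.* Write $X\preceq X'$ if $|X|\le C(\epsilon)^n(DQe^\Lambda)^\epsilon X'$ for all $\epsilon>0$. We use three facts.

(i) At most $nx$ places have $q_v\le x$. Hence $C^{|S|}\le C(\epsilon)^n\prod_{v\in S}q_v^\epsilon$ for any finite set $S$ of finite places. A finite $v\in R$ has $q_v\le e^{L_v}$ or $C_v\ge(q_v-1)/2$. Therefore
$$Q\ge2^{-n},\qquad \prod_{v\in R,\ v\nmid\infty}q_v\le C^nQ^2e^\Lambda,\qquad C^{|R|}\preceq1.$$
Also $\prod_vM_v=2^nQ^{1/2}H$.

(ii) Let $X_v\ge1$, with almost all equal to $1$. At most $3^n\prod X_v$ elements $x\in F$ satisfy $|x|_v\le X_v$ for all $v$. Indeed, by the product formula, two of them differ by at least $(\prod_{v\nmid\infty}X_v)^{-1/n}$ in some embedding, and we compare volumes.

(iii) The convexity bound gives $\lambda_{-1},\lambda_0\preceq1$ and $L(1,\eta)\le C(\epsilon)^n(D\,\mathrm N\mathfrak d)^\epsilon$, where $\mathfrak d$ is the conductor of $\eta$.

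*The elliptic distribution.* A class with $t\ne0$ is determined by $j=t^2/d$. By (ii) and Proposition 1.2(b), at most $C^ne^\Lambda$ such classes contribute. If $t=0$, then $d$ has even valuation outside $R$, which leaves at most $2^{|R|}|\mathrm{Cl}_F[2]|$ classes. For every contributing class,
$$\prod_{v\notin R}|j-4|_v^{-1}=\prod_{v\in R}|j-4|_v\le8^ne^\Lambda .$$
Outside $R$, the ideal $\mathfrak d$ divides $j-4$. At a finite $v\in R$, its local factor divides $4\mathfrak p_v$. So $L(1,\eta)\preceq1$. By Proposition 1.2(c), (d) and fact (i), the product of the local factors is $\preceq Q^{1/2}H$. Hence
$$J_{\rm ell}\preceq|\mathrm{Cl}_F[2]|\,(DQ)^{1/2}e^\Lambda H.$$

*The split distribution.* If $\mathcal A^u(\alpha)\ne0$, then $|\log|\alpha|_v|\le L_v$ for $v\ne u$, and so $|\log|\alpha|_u|\le\Lambda$. If $u$ is finite and $|\alpha|_u\ne1$, this forces $q_u\le e^\Lambda$. By (ii), at most $C^ne^{3\Lambda}$ elements $\alpha$ contribute. For those with $\alpha\ne1$, formula (1.4) and the product formula give
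$$\sum_{u\notin R}|\mathcal A_u^\flat(\alpha)|\le\sum_u\big(|\log|\alpha|_u|+|\log|\alpha-1|_u|\big)\ll n+\Lambda .$$
For $\alpha=1$, the terms with $u\notin R$ vanish by (1.4). For $u\in R$ we apply Proposition 1.2(c). Hence
$$J_{\rm spl}\preceq(DQ)^{1/2}e^{3\Lambda}H\log(\mathbf kY).$$

*The one-dimensional and residual distributions.* In the local Grothendieck group, $\mu_v\circ\det$ is $\mathcal J(\mu_v,\mu_v,\frac12)$ minus an irreducible tempered representation. So the local traces in $J_{\rm one}$ are at most $1$ in absolute value for $v\notin P$, and are $O(e^{L_v}H_v)$ for $v\in P$. Two contributing characters differ by a quadratic character unramified at all finite places. There are at most $2^n|\mathrm{Cl}_F[2]|$ of these.

This proves the first bound. The second follows from $C_{\mathfrak X}\ge C^{-n}D^{3/2}Q\,\mathbf k$ and Minkowski's bound $|\mathrm{Cl}_F|\le\zeta(1+\epsilon)^nD^{(1+\epsilon)/2}$. ∎

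### 2.2 Fields of large degree

The factor $C^n$ makes Proposition 2.1 useless when $C_{\mathfrak X}$ is only exponential in $n$. This happens, for example, in class field towers. For that range we use the following theorem. For a finite set $\Delta\subset\mathrm{GL}_3(F)$, put $\hat h(\Delta)=\frac1n\sum_v\log^+\varrho_v(\Delta)$, where $\varrho_v$ is the joint spectral radius for the normalized absolute value at $v$.

**Theorem** (Breuillard [Br]). *There is an absolute $\epsilon_0>0$ such that $\hat h(\Delta)>2\epsilon_0$ whenever $\Delta$ generates a group that acts strongly irreducibly and is not virtually solvable.*

We also need a count in the spirit of Loher and Masser [LM].

**Lemma 2.2.** *Let $E$ be a number field of degree $e$, let $\sigma_0$ be a complex embedding, and let $X\ge1$. The number of algebraic integers $\varepsilon\in E$ with $|\sigma_0\varepsilon|=1$ and $\prod_\sigma\max(1,|\sigma\varepsilon|)\le X$ is $O(e^2X^2)$.*

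*Proof.* Suppose $e+1$ of them have $\sigma_0$-images on an arc of length $\beta$. Their Vandermonde determinant is a nonzero algebraic integer. At $\sigma_0$ it is at most $\beta^{e(e+1)/2}$. At the other embeddings we use Hadamard's inequality. Taking the norm gives $1\le(\beta(e+1)X^2)^{e(e+1)/2}$. So every arc shorter than $1/((e+1)X^2)$ contains at most $e$ of the images. ∎

**Proposition 2.3.** *There is an absolute $\epsilon_1>0$ with the following property. If $r+2\le\epsilon_1n$, then $C_{\mathfrak X}\ge e^{\epsilon_0n/8}$. If in addition $\Lambda\le\epsilon_0n$, then*
$$|\mathcal E(h)|\le e^{-\epsilon_0n/8}e^{C\Lambda}C_{\mathfrak X}H.$$

*Proof.* For small $\epsilon_1$, there are at least $n-2r\ge3$ real square-integrable places. Hence $J_{\rm spl}=0$ and $\mathrm{tr}\,\mathcal J_\mu(f)=0$.

Form $P'$ by adding one or two of these places to $S_\infty^{ps}$, so that the set $\Sigma$ of remaining square-integrable places has even cardinality. Let $B$ be the quaternion algebra ramified exactly at $\Sigma$, and let $G'=B^\times/\mathbb G_m$. The quotient $G'(F)\backslash G'(\mathbb A)$ has volume $2D^{3/2}$. Put $r'=|P'|$ and $\rho=\epsilon_0n/r'$. Since $\rho\ge\epsilon_0/\epsilon_1$, we may assume that $\rho$ is large.

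By the ball of radius $x$ in $\mathrm{PGL}_2(F_v)$ we mean the union of the sets $K_v\,\mathrm{diag}(a,1)K_v$ with $|\log|a||\le x$. Define $\Omega=\prod\Omega_v$, where $\Omega_v$ is

- the whole group $G'(F_v)$ for $v\in\Sigma$;
- the ball of radius $\rho+L_v$ for $v\in P'$;
- the ball of radius $L_v$ for finite $v\notin\Sigma$.

*Step 1: rational points.* We claim that
$$\mathcal N:=\sup_{x\in G'(\mathbb A)}\#\big(G'(F)\cap x\Omega x^{-1}\big)\le C^{r'}n^2e^{C\Lambda}e^{r'\rho/4}.\tag{2.1}$$
Let $\Delta$ be one of these finite sets. The joint spectral radius is invariant under conjugation, so
$$\hat h(\mathrm{Ad}\,\Delta)\le(r'\rho+\Lambda)/n\le2\epsilon_0.$$
Embed $G'(F)$ in $\mathrm{SO}(3)$ by a real place of $\Sigma$. By Breuillard's theorem, $\langle\Delta\rangle$ is not dense. So it has order at most $60$, or it has a subgroup of index at most two consisting of rotations about one axis.

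In the latter case, that subgroup lies in $E^\times/F^\times$ for a quadratic subfield $E\subset B$. Then $|\Delta|$ is at most twice the number of $\gamma\in E^\times/F^\times$ that lie in $x\Omega^2x^{-1}$. Such a $\gamma$ is determined by $\varepsilon=\gamma/\bar\gamma$, which is an eigenvalue of $\mathrm{Ad}\,\gamma$. Above a place that does not split in $E$, and in particular above $\Sigma$, we have $|\varepsilon|=1$. Above a split place $v$, the two values of $\log|\varepsilon|$ are opposite, and at most twice the radius of $\Omega_v$.

We can therefore sort the $\varepsilon$ into at most $C^{r'}e^{C\Lambda}$ classes so that the quotient of two members of a class is a unit with $|\log|\cdot||\le\rho/8$ at all archimedean places. Lemma 2.2 applies to these quotients with $X=e^{r'\rho/8}$. This proves (2.1).

*Step 2: the elliptic distribution.* Let $\theta'_v\ge0$ be the normalized orbital integrals of $\mathbf 1_{\Omega_v}$. Let $J'$ be the expression $J_{\rm ell}$ formed with the $\theta_v'$. Unfolding gives
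$$J'=\int_{G'(F)\backslash G'(\mathbb A)}\sum_{\gamma\ne1}\mathbf 1_\Omega(x^{-1}\gamma x)\,dx\le2D^{3/2}\mathcal N .$$
We now compare $\theta_v$ with $\theta'_v$.

- For $v\in\Sigma$, formula (1.6) gives $|\theta_v|\le f_v(1)\theta_v'$.
- For finite $v\notin\Sigma$, the construction in §6.1 gives $|f_v|\le\zeta_v(2)C_vH_v\mathbf 1_{\Omega_v}$.
- For $v\in P'$, scale to $|d|=1$ and put $Z=e^{(\rho+L_v)/2}$. In (1.1) keep only the region $|x|\le cZ$, $cZ/2\le|y|\le cZ$. On the support of $\theta_v$, these matrices lie in $\Omega_v$, so $\theta'_v\gg Z$ there. Hence $|\theta_v|\ll e^{-\rho/2}H_v\theta_v'$.

No constant is lost outside $P'$. Thus
$$|J_{\rm ell}|\le C^{r'}e^{-r'\rho/2}\mathcal N\,C_{\mathfrak X}H.$$

*Step 3: the one-dimensional distribution.* Define $\Omega'$ like $\Omega$, but with radius $\rho/2$ at $P'$ and radius $0$ at the finite places outside $\Sigma$. Then $\Omega'\Omega'^{-1}\subset\Omega$ and
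$$\mathrm{vol}\,\Omega'\ge C^{-r'}e^{r'\rho/2}\,2D^{3/2}/C_{\mathfrak X}.$$
Let $\Xi$ be the group of quadratic Hecke characters that are trivial on the reduced norms of $\Omega'$. Their common kernel in $G'(F)\backslash G'(\mathbb A)$ has volume $2D^{3/2}/|\Xi|$. The set $\Omega'$ maps into it with fibres of size at most $\mathcal N$. Therefore
$$1\le|\Xi|\le C^{r'}e^{-r'\rho/2}\mathcal N\,C_{\mathfrak X}.\tag{2.2}$$
The quotient of two characters contributing to $J_{\rm one}$ is quadratic, unramified at the finite places, and trivial at the finite places of $\Sigma$. It lies in $\Xi$ once it is trivial at $P'$. Hence $|J_{\rm one}|\le2^{r'}|\Xi|e^{C\Lambda}H$.

Finally $r'\rho=\epsilon_0n$, and $C^{r'}n^2\le e^{\epsilon_0n/8}$ if $\epsilon_1$ is small. Inserting (2.1) gives the bound for $\mathcal E(h)$. The inequalities (2.1) and (2.2) also hold with all $L_v=0$, and then give the lower bound for $C_{\mathfrak X}$. ∎

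Since always $C_{\mathfrak X}\ge C^{-n}$, every similarity class satisfies
$$C_{\mathfrak X}\ge C^{-r-1}e^{cn}.\tag{2.3}$$

### 2.3 Proof of Theorem B

Let $C_1$ be a large absolute constant, and note that $r\le\Lambda$.

- If $C_{\mathfrak X}\ge C_1^n$, the factor $C^n$ in Proposition 2.1 is at most $C_{\mathfrak X}^{1/20}$.
- If a hypothesis of Proposition 2.3 fails, then $n\ll1+\Lambda$, and that factor is at most $Ce^{C\Lambda}$.
- Otherwise Proposition 2.3 applies, and $e^{-\epsilon_0n/8}\le C_{\mathfrak X}^{-\delta}$ for small $\delta$, because $C_{\mathfrak X}<C_1^n$. ∎

The case $P=\emptyset$ is Corollary C(1). From now on we assume $\delta\le\frac15$.

## 3. Counting automorphic representations

### 3.1 Majorants and a local bound

For $v\in P$ let $I_v$ be admissible, with $I_v\subset[-T_v,T_v]$ if $v\mid\infty$. Put $p_v=T_v$, $T_v^2+m_v^2$ or $\log q_v$, according as $v$ is real, complex or finite. Assume $L_v\ge10\log q_v$ for finite $v$.

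**Lemma 3.1.** *There are functions $h_v^\pm$ as in Theorem B such that $h_v^-(\xi)\le\mathbf 1_{I_v}(\mathrm{Re}\,\xi)\le h_v^+(\xi)$ for all parameters of $\mathfrak X_v$, and*
$$\int(h_v^+-h_v^-)\,d\nu_v\ll p_v/L_v.$$
*For finite $v$ we have $H_v\ll L_v$. For $v\mid\infty$ we have $H_v\ll1+|I_v|$, the functions $h_v^\pm$ have total variation $O(1)$, and on $\mathbb R$*
$$|h_v^\pm-\mathbf 1_{I_v}|(\xi)\ll\sum_{x\in\partial I_v\cup\{0\}}(1+L_v|\xi-x|)^{-10}.$$

*Proof.* We drop the index $v$. Let $\beta$ be smooth, even, positive on $(-\frac12,\frac12)$ and zero elsewhere. Scale it so that $\phi=\hat\beta^2$ has integral one. Then $\phi(iy)\gg e^{|y|/2}$. Let $\psi$ be the convolution of $\phi$ with $x\mapsto\int_{|y|\ge|x|-1}\phi$. It is a Schwartz function with spectrum in $[-1,1]$, and $\psi(x)\gg\int_{|y|\ge|x|}\phi$.

Put $\phi_L(\xi)=\frac L2\phi(\frac{L\xi}2)$. For archimedean $v$ define
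$$h^\pm(\xi)=\mathbf 1_I*\phi_L(\xi)\pm C\sum_{x\in\partial I}\psi\big(\tfrac L2(\xi-x)\big)\pm C'\phi(L\xi).$$
For large $C$, the first two terms already give the inequalities on $\mathbb R$. Their sum is bounded on $\mathbb R$ and has exponential type at most $L/2$. It is therefore $O(e^{L|y|/2})$ at $\xi=iy$, and it is real there if $w_v=2$. For large $C'$, the last term ensures $h^+\ge1$ and $h^-\le0$ on $i\mathbb R$.

For finite $v$, lift $I$ to a fundamental domain symmetric about $0$, and periodize the first two terms. Replace $\phi(L\xi)$ by
$$\Big(J^{-1}\sum_j\beta(2j/J)q^{2ij\xi}\Big)^2,\qquad J=L/\log q.$$
This has mean $O(1/J)$, and it is $\gg e^{L|y|/2}$ at $iy$ and at $\pi/\log q+iy$. The stated bounds follow from these formulas. ∎

**Proposition 3.2.** *The number of $\pi\in\mathfrak X$ with $\mathrm{Re}\,\xi_v(\pi)\in I_v$ for all $v\in P$ differs from $C_{\mathfrak X}\prod\nu_v(I_v)$ by at most*
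$$C_{\mathfrak X}\sum_{u\in P}\frac{Cp_u}{L_u}\prod_{v\ne u}\Big(\nu_v(I_v)+\frac{Cp_v}{L_v}\Big)+Ce^{C\Lambda}C_{\mathfrak X}^{1-\delta}\log Y\prod_{v\in S_\infty^{ps}}(1+|I_v|).$$

*Proof.* Apply Theorem B to each term in Selberg's inequalities
$$\prod_vh_v^+-\sum_u(h_u^+-h_u^-)\prod_{v\ne u}h_v^+\le\prod_v\mathbf 1_{I_v}\le\prod_vh_v^+.\qquad∎$$

*Proof of Corollary C(2) and (3).* By (2.3), $M\gg_r1$ and $V\gg_r1$. For (2), take $T_v=2+|x_v|$ and $L_v=\max(1,c_r\log M)$, with $c_r$ small.

For (3), take $P=S_\infty^{ps}\cup\{u\}$ and all $L_v=c_r\log V$. The second error term is then $O_r(V^{1-\delta/2})$. This choice is allowed if $c_r\log V\ge10\log q_u$. Otherwise the claim follows from $N\ll_rV$, which is Proposition 3.2 with $P=S_\infty^{ps}$ and $L_v=1$. ∎

### 3.2 The secondary terms

Suppose $P=S_\infty^{ps}=\{u\}$ with $u$ real. Consider the following terms of Proposition 1.1:

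- the elliptic terms with $t=0$ and $d<0$ at $u$;
- the terms of $J_{\rm spl}$ with $\alpha=\pm1$ that do not contain $\mathcal A_u^\flat$, including $D^{1/2}\lambda_0\mathcal A(1)$.

By (5.1), the factor at $u$ in each of them is a constant multiple of $g_u(0)$. So their sum is $\kappa_{\mathfrak X}g_u(0)$, where $\kappa_{\mathfrak X}$ is an explicit finite sum that does not depend on $h_u$.

If $F=\mathbb Q$ and no local class is square-integrable, put
$$e_\pm=\prod_v\frac{\mu_{1,v}(\pm1)+\mu_{2,v}(\pm1)}{w_v}.$$
Otherwise put $e_\pm=0$. With Euler's constant $\gamma_0$, define
$$a_{\mathfrak X}=-\frac{2e_++e_-}{2\pi},\qquad b_{\mathfrak X}=\frac{\mathrm{Re}\,\kappa_{\mathfrak X}}\pi+\frac{e_+(2-\gamma_0+\log\frac\pi2)+e_-(1+\log2\pi)}{2\pi}.\tag{3.1}$$
By fact (i) of §2.1, $|e_\pm|\ll C_{\mathfrak X}^{1/2}$.

**Lemma 3.3.** *For $I_u=[-T,T]$ and $h=h_u^\pm$, we have $\mathcal E(h)=V'+O(C^nC_{\mathfrak X}e^{4L_u}\log2T)$.*

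*Proof.* The bounded variation of $h$ gives $g_u(x)\ll1/|x|$. By (5.2), $\theta_u(2\cos\vartheta,1)\ll1/\sin\vartheta$.

For an elliptic class with $t\ne0$, the number $j=t^2/d\notin\{0,4\}$ is an algebraic integer. Its conjugates away from $u$ lie in $[0,4]$. So $|j|_u$ and $|j-4|_u$ are at least $4^{-n}$. At $u$ we have $j=2\pm2\cosh x$ or $j=4\cos^2\vartheta$, and it follows that $|\theta_u(t,d)|\le C^n$. The same bound holds if $t=0$ and $d>0$ at $u$.

The term $J_{\rm spl}$ vanishes if $n\ge3$. If $n\le2$, an element $\alpha\ne\pm1$ can contribute only if it is $\pm p^i$ (for $n=1$) or a unit (for $n=2$). The factor at $u$ is then $\mathcal A_u(\alpha)$. This is $O(1)$, because $|\log|\alpha|_u|\gg1$. In $J_{\rm one}$, the factor at $u$ is $O(e^{L_u/2})$.

The proof of Proposition 2.1, with $H_u$ replaced by $C^n$, bounds all these terms by the stated error. It also gives $|\kappa_{\mathfrak X}|\le C^nC_{\mathfrak X}$. Furthermore $g_u(0)=T/\pi+O(1)$.

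There remain the terms $\mathcal A_u^\flat(\pm1)\mathcal A^u(\pm1)$. They vanish unless $F=\mathbb Q$ and no local class is square-integrable. In that case (1.3) gives $\mathcal A_p=w_p^{-1}(\bar\mu_{1,p}+\bar\mu_{2,p})\mathbf 1_{\mathbb Z_p^\times}$. By Lemma 5.1, these terms contribute
$$\frac1{4\pi}\int_{-T}^T\Big(e_+\big(\log\tfrac\pi2-\gamma_0-2\log|\xi|\big)+e_-\log\frac{2\pi}{|\xi|}\Big)d\xi+O(e_+\log 2T).$$
Since $\mathcal E(h)$ is real, the lemma follows. ∎

*Example.* For the even and odd forms of level one, $e_+=1$, $e_-=\pm1$ and $\kappa_{\mathfrak X}=\frac12\gamma_0\mp\frac14\log2$. Thus $V'$ equals
$$-\frac{3}{2\pi}T\log T+\frac{6+4\log\pi-\log2}{4\pi}T\qquad\text{and}\qquad-\frac1{2\pi}T\log T+\frac{2-3\log2}{4\pi}T,$$
respectively. This agrees with [St], and the sum agrees with the formula in the introduction.

### 3.3 The proof of the asymptotic formula

We first show that, after decreasing $\delta$, every $L\ge1$ satisfies
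$$|N-V-V'|\le V(e^{C\tau/L}-1)+e^{CrL}V^{1-\delta}\tau.\tag{3.2}$$
Take $P=S_\infty^{ps}$, $I_v=[-T_v,T_v]$ and $L_v=L$. Since $\nu_v(I_v)\asymp T_vp_v$, the first term of Proposition 3.2 is at most the first term of (3.2).

Suppose that $r\ge2$ or that there is a complex place. Then $(\min T_v)\prod T_v\le(\prod T_vp_v)^{3/4}$. Hence
$$\log Y\prod T_v\le C^r\tau\Big(\prod T_vp_v\Big)^{4/5},$$
and (3.2) follows.

Now suppose that $S_\infty^{ps}$ is one real place. It suffices to show
$$\mathcal E(h^\pm)-V'\ll e^{CL}V^{1-\delta}/T.$$
By (2.3), $C^nC_{\mathfrak X}\ll C_{\mathfrak X}^\beta$ for an absolute $\beta\geq1$. Put $T_0=(2+C_{\mathfrak X})^{2\beta}$. For $T\ge T_0$, Lemma 3.3 gives the bound $e^{4L}T^{1/2}\log2T$, which is enough.

For $T\le T_0$, Theorem B gives $\mathcal E(h^\pm)\ll e^{CL}C_{\mathfrak X}^{1-\delta}T\log T_0$. Compare this with Lemma 3.3 at $T=T_0$ and $L=1$. Since $a_{\mathfrak X}\ll C_{\mathfrak X}^{1/2}$, we obtain $b_{\mathfrak X}\ll C_{\mathfrak X}^{1-\delta}\log T_0$. So $V'$ satisfies the same bound as $\mathcal E(h^\pm)$. In this range $V$ is at most a fixed power of $2+C_{\mathfrak X}$. This proves (3.2), with a smaller $\delta$.

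*Proof of Theorem A.* Let $C$ be the constant in (3.2). If $\log V\ge2Cr/\delta$, take $L=\delta\log V/(2Cr)$. The second term of (3.2) is then $V^{1-\delta/2}\tau\ll V\tau/\log(2+V)$, and the theorem follows.

Otherwise take $L=1$. By (2.3), $V\ge e^{-O(r)}\prod T_v^2$. Hence (3.2) gives $|N-V-V'|\le e^{O(r)}V$. We also have $\prod T_v\le e^{O(r)}$, so $\tau\gg r$ by the inequality of the means. Thus $r\tau/\log(2+V)\gg r$, and the theorem holds for large $A$. ∎

*Proof of Corollary C(4).* By strong approximation, the counting function is $\sum_{\mathfrak X}m_{\mathfrak X}N_{\mathfrak X}$. The sum is over the finitely many classes with $w_\infty=2$, central character trivial on $\mathbb R_{>0}$, and $m_{\mathfrak X}=\dim\pi_f^U\ne0$. Here $m_{\mathfrak X}$ depends only on the class.

Over $\mathbb Q$ we have $C_{\mathfrak X}\gg1$ and $V=C_{\mathfrak X}(T^2+O(1))/8\pi^2$. Comparing leading terms with Selberg's Weyl law gives $\sum m_{\mathfrak X}C_{\mathfrak X}=2\pi\,\mathrm{vol}(\Gamma\backslash\mathbb H)$. Now sum Theorem A over the classes. ∎

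# Part II — Local harmonic analysis on GL(2)

We fix a place and omit the index $v$ where possible.

## 4. The intertwiner and its derivative

### 4.1 The transform $\theta^\flat$

Put $p(x)=x^2-tx+d$. Locally in $d$, we may take $f$ in (1.1) to be compactly supported on $M_2(F_v)$. The integral over $y$ is $O_f(1+|\log|p(x)||)$. Where $|p(x)|\ge\epsilon$, it is Lipschitz in $(t,d)$ with constant $O_f(1/\epsilon)$. The set where $|p(x)|\le\epsilon$ has measure $O(\epsilon^{1/2})$. So $\theta$ is locally Hölder continuous.

Expanding (1.2) gives
$$\theta^\flat(t,d)=\kappa\int\frac{\theta(t+y,d)-\theta(t,d)\mathbf 1_{|y|\le1}}{|y|}dy+\kappa'\theta(t,d).\tag{4.1}$$
For finite, real and complex $v$, the pair $(\kappa,\kappa')$ is respectively
$$(\zeta_v(1)\log q,\ \ell_v),\qquad(\tfrac12,\ \log2\pi+\gamma_0),\qquad(\tfrac1{2\pi},\ 2\log2\pi+2\gamma_0).$$
In particular $\theta^\flat$ is continuous. Moreover
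$$\theta^\flat(bt,b^2d)=\bar\omega(b)\big(\theta^\flat(t,d)+\theta(t,d)\log|b|\big).\tag{4.2}$$

**Lemma 4.1.** *Let $Z\ge2$, with $Z\ge q$ if $v$ is finite. Suppose that $\theta(\cdot,d)$ is bounded by $M$ and supported in $|t|\le Z$. Suppose also that $|t_0|\le Z$, and that $|\theta(t_0+y,d)-\theta(t_0,d)|\le MZ|y|^{1/4}$ for $|y|\le 1$. Then $\theta^\flat(t_0,d)\ll M\log Z$.*

*Proof.* Split the integral in (4.1) at $|y|=Z^{-4}$. ∎

### 4.2 The local identity

Let $\mu$ be unitary and $\chi=\mu^2/\omega$. Realize $\mathcal J(\mu,\omega/\mu,s)$ on functions on $F_v^2\smallsetminus0$ with
$$\varphi(bx)=\bar\chi(b)|b|^{-1-2s}\varphi(x),\qquad (g\varphi)(x)=\mu(\det g)|\det g|^{s+1/2}\varphi(xg).$$
The spaces for different $s$ are identified by restriction to $\mathbb S=\{\|x\|=1\}$, which carries its invariant probability measure.

Let $\mathcal F(s)$ be the Fourier transform with kernel $\psi(x_1y_2-x_2y_1)$, where $dx$ is self-dual for $\psi$. It intertwines this representation with $\mathcal J(\omega/\mu,\mu,-s)$. On each $K$-type it is holomorphic and invertible for $|\mathrm{Re}\,s|<\frac12$, with polynomial growth in vertical strips. At a finite place with $\chi$ unramified, it acts on the radial vector by $L(1-2s,\bar\chi)/L(1+2s,\chi)$. If $\chi=1$, then $\mathcal F(0)$ fixes $\|x\|^{-1}$, and so is the identity.

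The operator $\frac12\mathcal F(0)^{-1}\mathcal F'(0)$ is, up to sign, a two-dimensional version of Burnol's conductor operator [Bu].

**Proposition 4.2.** *The function $\mathcal B=\mathcal A^\flat-\mathcal W$ is continuous and integrable on $F_v^\times$, and*
$$\tfrac12\mathrm{tr}\big(\mathcal F(0)^{-1}\mathcal F'(0)\mathcal J_\mu(f)\big)=\int\mathcal B(a)\mu(a)\,d^\times a .$$

*Proof.* Put $U_z=\mathcal F(0)^{-1}\mathcal F(z/2)$. Since $f$ is $K$-finite, the function $\mu\mapsto\mathrm{tr}(\mathcal J_\mu(f)U_z)$ is smooth and rapidly decreasing, uniformly for small complex $z$. Its inverse Mellin transform $\mathcal B_z(a)$ is continuous in $a$ and holomorphic in $z$. The derivative $\partial_z\mathcal B_z|_{z=0}$ is continuous and integrable. We must identify it with $\mathcal A^\flat-\mathcal W$.

Write $\zeta=\zeta_v$, and let $z>0$ be small. The Fourier transform of $\|y\|^{-z}$ is $\frac{\zeta(2-z)}{\zeta(z)}\|x\|^{z-2}$. Hence
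$$U_z\varphi(x)=\frac{\zeta(2-z)}{\zeta(z)}\int_{F_v^2}\|x-y\|^{z-2}\|y\|^{-z}\varphi(y)\,dy,$$
and the integral converges absolutely.

Use polar coordinates $y=by'$, with $y'\in\mathbb S$ and $dy=\frac{\zeta(1)}{\zeta(2)}|b|\,db\,dy'$. Combine the integral over $b$ with the integral over $\mathrm{PGL}_2$. This shows that $\mathcal J_\mu(f)U_z$ has the continuous kernel
$$\frac{\zeta(1)\zeta(2-z)}{\zeta(2)\zeta(z)}\int_{\mathrm{GL}_2(F_v)}f(g)\mu(\det g)|\det g|^{1/2}\|xg-y'\|^{z-2}dg$$
on $\mathbb S\times\mathbb S$. The operator has finite rank, so its trace is the integral over the diagonal.

The functional equation of the spherical function says that, for an invertible matrix $X$,
$$\int_{\mathbb S}\|xX\|^{z-2}dx=|\det X|^{z-1}\int_{\mathbb S}\|xX\|^{-z}dx .$$
Define $\rho_z(X)$ as the last integral divided by
$$\int_{\mathbb S}|x_1|^{-z}dx=\frac{\zeta(2)\zeta(1-z)}{\zeta(1)\zeta(2-z)}.$$
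Take $X=g-1$, and note that $\det X=1+\det g-\mathrm{tr}\,g$. Writing $\theta[\,\cdot\,]$ for the transform (1.1), we obtain for $a\ne1$
$$\zeta(1)\mathcal B_z(a)=\frac{\zeta(1-z)}{\zeta(z)}\int|1+a-t|^{z-1}\,\theta\big[f\rho_z(\cdot-1)\big](t,a)\,dt .$$

On the set $\det g=a$ we have $X\ne0$. So $\rho_z=1-z\lambda+O(z^2)$ uniformly on the support, where $\lambda$ is continuous and invariant under conjugation by $K$. The kernel $\frac{\zeta(1-z)}{\zeta(z)}|y|^{z-1}$ is an approximate identity on compact sets as $z\to0$. Therefore
$$\zeta(1)\,\partial_z\mathcal B_z(a)\big|_{z=0}=\theta^\flat(1+a,a)-\theta\big[f\lambda(\cdot-1)\big](1+a,a).$$
For $g=\left(\begin{smallmatrix}a&x\\0&1\end{smallmatrix}\right)$ we have $\rho_z(g-1)=\|(a-1,x)\|^{-z}$. So the last term is $\zeta(1)\mathcal W(a)$. This proves the identity for $a\ne1$. It holds at $a=1$ by continuity. ∎

Now let $f$ be basic. After twisting, we may assume that its character is trivial. Then $\mathcal W(a)$ vanishes off $\mathfrak o^\times$, and on $\mathfrak o^\times$ it equals $\int_{\mathfrak o}\log\max(|a-1|,|x|)\,dx$. The action of $\mathcal F(s)$ on the radial vector gives
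$$\mathcal B=\log q\sum_{j\ne0}q^{-|j|}\mathbf 1_{v(a)=2j}.$$
Adding the two proves (1.4).

## 5. Harmonic analysis on $\mathrm{GL}(2,\mathbb R)$ and $\mathrm{GL}(2,\mathbb C)$

### 5.1 Proof of Proposition 1.2 at the archimedean places

For the discrete series of weight $k$, formula (1.6) gives
$$f(1)=\frac{k-1}{4\pi^2},\qquad\theta(2\cos\vartheta,1)=-\frac{\sin((k-1)\vartheta)}{\pi}.$$

For a principal series class we use the trace Paley–Wiener theorem [CD]. It provides a $K$-finite $f$ with trace $h$ on the given series, and trace zero on all other principal and discrete series. The Plancherel formula gives $f(1)=\int h\,d\nu$. Inverting (1.3) gives
$$\mathcal A(a)=\frac{\bar\mu_1(a)g(\log|a|)+\bar\mu_2(a)g(-\log|a|)}{\varrho\,w},\tag{5.1}$$
where $\varrho=2$ for $\mathbb R$ and $\varrho=2\pi$ for $\mathbb C$. Over $\mathbb C$ this determines $\theta$.

Over $\mathbb R$, it gives $\theta(2\cosh y,1)=\frac1{2\pi w}\int h(\xi)\cos(2\xi y)\,d\xi$. We claim that, for $0\le\vartheta\le\pi$,
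$$\theta(2\cos\vartheta,1)=\frac1{2\pi w}\int h(\xi)\Psi(\vartheta,\xi)\,d\xi,\qquad \Psi=\begin{cases}\dfrac{\cosh((\pi-2\vartheta)\xi)}{\cosh\pi\xi},&\chi=1,\\[2ex] \dfrac{\sinh((\pi-2\vartheta)\xi)}{\sinh\pi\xi},&\chi=\mathrm{sign}.\end{cases}\tag{5.2}$$
Let $l\ge1$ with $(-1)^{l+1}=\chi(-1)$. The trace of $f$ vanishes on the discrete series of weight $l+1$. By the character formula, this means
$$\int_0^\pi\theta(2\cos\vartheta,1)\sin l\vartheta\,d\vartheta=2\int_0^\infty\theta(2\cosh y,1)e^{-ly}dy .$$
These moments, together with the parity of $\theta(\cdot,1)$, determine the left side of (5.2). The right side has the same parity and the same moments, because
$$\int_0^\pi\Psi\sin l\vartheta\,d\vartheta=\frac{2l}{l^2+4\xi^2}=2\int_0^\infty\cos(2\xi y)e^{-ly}dy.$$
This proves (5.2). We note the bounds
$$|\Psi|\le1,\qquad\partial_\vartheta\Psi\ll1+|\xi|,\qquad\int|\Psi|\,d\xi\ll1/\sin\vartheta.$$

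Parts (a) and (b), and the bound $|\theta|\ll H_v$, now follow in all cases. For $|d|=1$, the function $\theta$ is Lipschitz in the logarithm of an eigenvalue, with constant $O(H_vY_v)$. Up to exchanging the eigenvalues, that logarithm is a Hölder function of $t$, of exponent $\frac12$ for the usual absolute value. So Lemma 4.1 and (4.2) give the bound for $\mathcal A^\flat$. ∎

### 5.2 The values at $\pm1$

**Lemma 5.1.** *Let $v$ be a real principal series place. Up to an error $O\big(\|h\|_\infty+\int|h(\xi)|(1+|\xi|)^{-1}d\xi\big)$,*
$$\mathcal A^\flat(1)=\frac1{2\pi w}\int h(\xi)\Big(\log\frac\pi2-\gamma_0-2\log|\xi|\Big)d\xi,$$
$$\mathcal A^\flat(-1)=\frac{\mu_1(-1)+\mu_2(-1)}{4\pi w}\int h(\xi)\log\frac{2\pi}{|\xi|}\,d\xi .$$

*Proof.* By (4.1), $\theta^\flat(t,d)$ is the limit as $\epsilon\to0$ of
$$\frac12\int_{|y|>\epsilon}\theta(t+y,d)\frac{dy}{|y|}+(\log2\pi\epsilon+\gamma_0)\,\theta(t,d).$$
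Take $(t,d)=(2,1)$ and $\epsilon=\eta^2$. Then $2\pi w\mathcal A^\flat(1)$ is the integral of $h$ against the limit of
$$\frac12\int_\eta^\infty\cos(2\xi y)\Big(\coth\frac y2+\chi(-1)\tanh\frac y2\Big)dy+\frac12\int_\eta^\pi\Psi\cot\frac\vartheta2\,d\vartheta+\log(2\pi\eta^2)+\gamma_0 .$$

The bracket is $2e^{-y}/y$, plus a constant, plus an integrable function with integrable derivative. The constant contributes a multiple of $h(0)$. The last function contributes $O((1+|\xi|)^{-1})$ to the kernel.

Likewise, extend $\Psi\cot\frac\vartheta2$ by zero to $(0,\infty)$. It differs from $2e^{-(1+2|\xi|)\vartheta}/\vartheta$ by a function of $L^1$-norm $O((1+|\xi|)^{-1})$. For $\mathrm{Re}\,\lambda>0$ we have
$$\int_\eta^\infty e^{-\lambda y}\frac{dy}y=-\log(\eta\lambda)-\gamma_0+o(1).$$
So each of the two halved integrals equals $-\log(\eta(1+2|\xi|))-\gamma_0$, within these errors. This gives the first formula.

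For $d=-1$, write $t=2\sinh y$. By (5.1), the even part of $\theta(\cdot,-1)$ is
$$\frac{\mu_1(-1)+\mu_2(-1)}{4\pi w}\int h(\xi)\cos(2\xi y)\,d\xi.$$
The kernel is now $\int_{\epsilon/2}^\infty\cos(2\xi y)\coth y\,dy+\log2\pi\epsilon+\gamma_0$, and the same argument applies. ∎

## 6. Harmonic analysis over a non-archimedean field

We prove Proposition 1.2 at the finite places.

### 6.1 The principal series

Twist so that $\mu_2=1$. Let $\chi=\mu_1$ have conductor $\mathfrak p^N$, with $N\ge0$. For $j\ge0$, consider the matrices $g\in M_2(\mathfrak o)$ with $v(\det g)=j$ and $g_{21}\in\mathfrak p^N$. If $N\ge1$, require also $g_{11}\in\mathfrak o^\times$. On their scalar multiples put
$$f_j(zg)=\zeta_v(2)\,C_v\,q^{-j/2}\bar\chi(z)\bar\chi(g_{11}),$$
and put $f_j=0$ elsewhere. If $N=0$, the factors $\bar\chi$ are omitted.

For $v(d)=j$, the function $\theta_j(t,d)$ vanishes unless $t\in\mathfrak o$. In that case (1.1) gives
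$$\theta_j(t,d)=\frac{C_v}{1+q^{-1}}\sum_{i\ge N}\ \int_{v(p(x))\ge i}\bar\chi(x)\,dx,\tag{6.1}$$
where $x$ runs over $\mathfrak o$ if $N=0$, and over $\mathfrak o^\times$ otherwise.

If $N=0$, then $f_j$ is the normalized Hecke operator $T(\mathfrak p^j)$. With $f_{-1}=0$, the trace of $f_j-f_{j-2}$ on $\mathcal J(1,1,s)$ is $q^{js}+q^{-js}$ for $j\ge1$.

If $N\ge1$, then $f_j$ transforms on both sides under $\Gamma_0(\mathfrak p^N)$ by $\bar\chi(k_{11})$. It kills every infinite-dimensional irreducible representation whose conductor exceeds that of its central character $\chi$. By [Cas], this leaves only the $\mathcal J(\chi,1,s)$, on which $f_0$ is a projection of rank one.

For $j\ge1$, formula (6.1) vanishes unless $p$ has a unit root $\lambda$, and it then equals $\zeta_v(1)\bar\chi(\lambda)$. By (1.3), the trace of $f_j$ is $q^{js}$. Exchanging the roles of $\mu_1$ and $\mu_2$ produces the trace $q^{-js}$.

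Linear combinations of these functions give an $f$ with trace $h$. It satisfies (a), by the Plancherel formula, and (b). It is supported in the ball of radius $L_v$ and bounded by $\zeta_v(2)C_vH_v$.

The set where $v(p(x))\ge i$ lies in two discs of radius $q^{-i/2}$. So (6.1) is $O(C_vq^{-N/2})=O(C_v^{1/2})$. Replacing $t$ by $t+y$, with $y\in\mathfrak o$, affects only the terms with $i>v(y)$. Hence it changes $\theta_j$ by $O(C_v|y|^{1/2})$. Lemma 4.1 and (4.2) now give (c). Part (d) is the case $N=j=0$ of (6.1), where $p$ has no root or two simple roots modulo $\mathfrak p$. ∎

### 6.2 The square-integrable representations

We have $\mathrm{vol}(B_v^\times/F_v^\times)=2(q+1)/q^2$. So (1.6) gives $f(1)=\zeta_v(2)C_v$. It also gives (b).

Let $\mathfrak P$ be the maximal ideal of $B_v$. Twist $\sigma$ so that it is trivial on $1+\mathfrak P^{l+1}$, with $l\ge0$ as small as possible. Then $\dim\sigma$ is $1$ or $2$ if $l=0$. It is $2q^{l/2}$ if $l>0$ is even, and $(q+1)q^{(l-1)/2}$ if $l$ is odd [Car]. Thus $C_v\gg q^{1+\lceil l/2\rceil}$.

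Let $E=F_v[\gamma]$ and $W=E^\times\cap(1+\mathfrak P^{l+1})$. Put
$$\Delta(\gamma)=|t^2/d-4|=|1-\gamma/\bar\gamma|_E.$$
The character of $\sigma$ is constant on $\gamma W$. The elements $x\in W$ with $\Delta(\gamma x)<\Delta(\gamma)$ form either the empty set or a nontrivial coset of a subgroup. They therefore make up at most half of $W$.

By orthogonality and Weyl's integration formula, the mean of $\Delta\,|\mathrm{tr}\,\sigma|^2$ over $E^\times/F_v^\times$ is at most $2$. Hence
$$\Delta(\gamma)\,|\mathrm{tr}\,\sigma(\gamma)|^2\le4\,[E^\times:F_v^\times W].$$

- If $E$ is unramified, the index is $(q+1)q^{\lfloor l/2\rfloor}$, and $\mathrm{vol}(E^\times/F_v^\times)=1+q^{-1}$.
- If $E$ is ramified, the index is $2q^{\lceil l/2\rceil}$, and the volume is $2|\mathrm{disc}(E/F_v)|^{1/2}\ge2\,|2|\,q^{-1/2}$.

In both cases (1.6) gives $|\theta|\ll|2|^{-1}C_v^{1/2}$.

Finally, scale so that $v(d)\in\{0,1\}$, and let $t_0^2-4d$ be a square, possibly zero. Then $\theta(t_0,d)=0$. If $\theta(t,d)\ne0$, then $t\in\mathfrak o$ and $t^2-4d$ is not a square. Since $1+4\mathfrak p$ consists of squares, $|t^2-t_0^2|\ge|4(t^2-4d)|$. Using $|\mathrm{tr}\,\sigma|\le\dim\sigma$ in (1.6), we obtain
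$$|\theta(t,d)|\ll|4|^{-1}q\,\dim\sigma\,\max(1,|t_0|)^{1/2}\,|t-t_0|^{1/2}.$$
Lemma 4.1 and (4.2) give the bound for $\mathcal A^\flat$. This completes the proof of Proposition 1.2. ∎
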